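\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,latexsym}

\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\qed{\hfill$\Box$}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\head}[1]{\medskip\par\noindent{\bf #1}\ }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}
\title{A growth gap for diffeomorphisms\\ of closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The growth sequence of a diffeomorphism records the uniform norms of the
differentials of its iterates. Polterovich and Sodin found a gap among the
growth sequences on the interval. We show that a gap exists in every
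dimension, just above the bounded sequences, and that it is governed by
circle actions. On a closed manifold without a circle action, no
diffeomorphism of infinite order grows more slowly than a certain unbounded
function. On a manifold of dimension at least two with a smooth circle
action, every subexponential rate occurs. We also prove that a power of
$\log n$ bounds the growth from below on hyperbolic manifolds, on tori in
the presence of a periodic point, and on every closed manifold for maps
that fix an open set. No invariant volume or symplectic form is assumed.
\end{abstract}

\section{Introduction and main results}

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge 2$,
and let $\Diff(M)$ be its group of $C^1$-diffeomorphisms. The {\it growth
sequence} of $f\in\Diff(M)$ and its running maximum are
$$
\Gamma_n(f)=\max\big(\|Df^n\|_\infty,\|Df^{-n}\|_\infty\big),\qquad
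\Gamma^*_n(f)=\max_{0\le j\le n}\Gamma_j(f).
$$
More generally, for a finite set $S\subset\Diff(M)$ let $\Gamma_n^*(S)$ be
the maximum of $\|Dg\|_\infty$ over all words $g$ of length at most $n$ in
$S\cup S^{-1}$. A change of metric alters these sequences by bounded
factors.

The problem of deciding which growth sequences occur goes back to D'Ambra
and Gromov \cite{DG}. Polterovich and Sodin \cite{PS} proved that a
$C^2$-diffeomorphism of the interval grows either exponentially or at most
quadratically, and dimension one has since been studied in detail
\cite{B1,BM,W,DN}. In higher dimensions the restrictions known to us use an
invariant structure. Polterovich \cite{P} derived lower bounds for
symplectic maps from Floer theory, and \cite{AFLXZ} treats area-preserving
maps of surfaces near the exponential end. In the opposite direction,
Borichev \cite{B2} found arbitrarily slow unbounded growth on the two-torus,
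and Fuchs \cite{F} found it on oriented manifolds with an effective action
of the two-torus.

Our first result says that arbitrarily slow growth requires a continuous
symmetry of the manifold. By a {\it Lipschitz circle action} we mean a
continuous effective action of $\RR/\ZZ$ by Lipschitz homeomorphisms.

\begin{theorem}[Growth gap]\label{gap}
Suppose that $M$ has no Lipschitz circle action. Then there is a
non-decreasing function $w(n)\to\infty$, depending only on $M$, such that
every $f\in\Diff(M)$ with $\Gamma_n(f)=O(w(n))$ has finite order. More
generally, every finite set $S\subset \Diff(M)$ with
$\Gamma_n^*(S)=O(w(n))$ generates a finite group.
\end{theorem}

The hypothesis holds, for example, when $M$ is aspherical and $\pi_1(M)$
has trivial centre \cite{CR}. The function $w$ comes from a compactness
argument and is not effective. Our second result, which takes up most of
the paper, gives an explicit rate. Its proof is independent of
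Theorem~\ref{gap}, and it also applies to some diffeomorphisms of manifolds
which do have circle actions.

\begin{theorem}[Logarithmic bound]\label{log}
Let $f\in\Diff(M)$ have infinite order, and suppose that one of the
following holds:
\begin{itemize}
\item[(a)] $f$ is the identity on a non-empty open set;
\item[(b)] $M$ admits a metric of non-positive sectional curvature and
$\pi_1(M)$ has trivial centre;
\item[(c)] $M$ admits a metric of non-positive sectional curvature and $f$
has a periodic point.
\end{itemize}
Then there is $c>0$ such that for all $n\ge1$
$$
\Gamma_n^*(f)\ \ge\ c\,(\log n)^{1/(2d+1)^2}.
$$
\end{theorem}

Case (b) covers every diffeomorphism of infinite order of a closed
hyperbolic manifold, and case (c) applies to tori. Case (a) puts no
condition on $M$. It is a quantitative form of Newman's theorem \cite{N},
by which a periodic homeomorphism fixing an open set is the identity. The
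proofs of Theorems~\ref{gap} and~\ref{log} use only Lipschitz constants, so
both hold for bi-Lipschitz homeomorphisms.

One cannot replace $\Gamma_n^*$ by $\Gamma_n$ in Theorem~\ref{log}. Indeed,
by \cite[Corollary~1.8]{PS} every ball supports diffeomorphisms whose
growth is arbitrarily slow along a subsequence. However, such subsequences
are necessarily sparse.

\begin{cor}\label{most}
Let $f$ be as in Theorem~\ref{log}. For every $\epsilon>0$ there is
$\kappa>0$ such that, for all large $n$, the inequality
$\Gamma_j(f)>(\log n)^\kappa$ holds for all but at most $\epsilon n$
indices $j\in[1;n]$.
\end{cor}

\head{Proof:} Put $m=\lceil 2/\epsilon\rceil$ and $L=(\log n)^\kappa$.
Suppose that $A=\{j\in[1;n]:\Gamma_j(f)\le L\}$ has more than $\epsilon n$
elements. For $1\le t\le n/m$ the sets $A,A+t,\ldots,A+mt$ lie in $[1;2n]$,
so two of them meet. Hence $it\in A-A$ for some $1\le i\le m$.
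Submultiplicativity gives $\Gamma_{it}(f)\le L^2$, and so
$\Gamma_{m!\,t}(f)\le L^{2\cdot m!}$. If $2\cdot m!\,\kappa<(2d+1)^{-2}$
and $n$ is large, this contradicts Theorem~\ref{log} for $f^{m!}$. \qed

\medskip
Polterovich \cite[1.4.G(iv)]{P}, and Polterovich and Sodin \cite{PS0},
asked whether there is a closed manifold of dimension at least three on
which the volume-preserving diffeomorphisms with a fixed point obey a
universal lower bound. Theorem~\ref{log} and Corollary~\ref{most} provide
such a bound for the running maximum and for most indices. They do so on
every non-positively curved manifold, and without using the volume form. We
do not decide whether preservation of volume gives a bound for {\it every}
index, which is the literal form of their question.

\medskip
A smooth circle action destroys all gaps. Let $\mathcal U$ be the set of
positive non-decreasing unbounded sequences $u$ with $\log u(n)=o(n)$. We
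say that $f$ {\it attains} $u\in\mathcal U$ if
$$
0<\limsup_{n\to\infty}\frac{\Gamma_n(f)}{u(n)}<\infty .
$$

\begin{theorem}\label{nogap}
If $M$ has a smooth effective circle action, then every $u\in\mathcal U$ is
attained by a $C^\infty$-diffeomorphism isotopic to the identity.
\end{theorem}

This extends the range of the examples in \cite{B2,F} from torus actions to
circle actions, and from sublinear to subexponential rates. Like them, it
uses a skew product over a Liouville rotation, in the spirit of \cite{AK}.

\begin{cor}\label{iff}
Suppose that $d\le3$, or that $M$ admits a metric of non-positive
curvature. Then some $u\in\mathcal U$ is attained by no diffeomorphism if
and only if $M$ has no smooth effective circle action.
\end{cor}

\head{Proof:} In both cases a continuous effective circle action exists
only if a smooth one does. This is classical for surfaces, and is due to
Raymond \cite{R} for $d=3$. In non-positive curvature, a continuous action
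forces $\pi_1(M)$ to have non-trivial centre \cite{CR}, and then the
isometry group contains a circle \cite{LY}. Now apply Theorem~\ref{gap},
with $u(n)=\min(w(n),n)$, and Theorem~\ref{nogap}. \qed

\subsection*{An outlook}

Two points remain open. First, for $d\ge4$ our results do not decide
whether there is a gap on a manifold that has a Lipschitz circle action but
no smooth one. Second, we do not claim that the rate in Theorem~\ref{log}
is sharp. A twist supported in a ball shows that no bound faster than
linear is possible. Our basic estimate, Lemma~\ref{closing}, loses only
powers of $\Gamma^*_n$. The logarithm appears because we apply it
repeatedly, to higher and higher iterates.

\begin{question}
Under the assumptions of Theorem~\ref{log}, is $\Gamma_n^*(f)\ge c\,n^\kappa$
for some $\kappa=\kappa(d)>0$?
\end{question}

\section{Existence of the growth gap}

Here we prove Theorem~\ref{gap}. Write $\rho(g,h)=\sup_x\dist(gx,hx)$. Let
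$\mathcal B_L$ be the set of homeomorphisms $h$ of $M$ such that $h$ and
$h^{-1}$ are $L$-Lipschitz. It is compact for $\rho$, and composition and
inversion are continuous on it. We need two known results.

\head{Newman's theorem} \cite{N,D}. {\it There is $\epsilon_0>0$ such that
every non-trivial finite group of homeomorphisms of $M$ contains an element
$h$ with $\rho(h,\id)>\epsilon_0$.}

\head{The theorem of Repov\v s and \v S\v cepin} \cite{RS}. {\it A compact
group acting effectively on $M$ by Lipschitz homeomorphisms is a Lie
group.}

\medskip\noindent
The latter is the Lipschitz case of the Hilbert--Smith conjecture. (A proof
of the general case is announced in \cite{O}; we do not need it.)

\begin{lemma}\label{orders}
Suppose that $M$ has no Lipschitz circle action. For every $L$ there is
$q(L)$ such that each group contained in $\mathcal B_L$ has at most $q(L)$
elements.
\end{lemma}

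\head{Proof:} The closure of such a group is a compact Lie group containing
no circle, so it is finite. Suppose that $G_i\subset\mathcal B_L$ are
groups with $\#G_i\to\infty$. Along a subsequence they converge in the
Hausdorff metric to a set $G\subset\mathcal B_L$. This set is a group, and
hence finite. For large $i$, sending each element of $G_i$ to the nearest
element of $G$ defines a homomorphism. Its kernel lies within $\epsilon_0$
of the identity, so it is trivial. Thus $\#G_i\le\#G$, a contradiction.
\qed

\head{Proof of Theorem~\ref{gap}:} For integers $L\ge1$ choose
$\epsilon_L\searrow0$ with
$$
2L\,q(L)\,q(L+1)\,\epsilon_L\le\epsilon_0 .
$$
There is $N_L$ with the following property. If $k\le L$ and
$S=\{f_1,\ldots,f_k\}$ satisfies $\Gamma^*_{N_L}(S)\le L$, then there are
$h_1,\ldots,h_k$ which generate a group contained in $\mathcal B_L$ and
satisfy $\rho(h_i,f_i)\le\epsilon_L$. Indeed, otherwise a sequence of
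counterexamples with $N\to\infty$ would accumulate at a tuple all of whose
words lie in $\mathcal B_L$. We may assume that $0=N_0<N_1<\cdots$. Put
$$
w(n)=\sqrt L\qquad\text{for }N_{L-1}<n\le N_L .
$$

Suppose that $\Gamma_n^*(S)\le Cw(n)$ for all $n\ge 1$. For each integer
$L\ge L_0=\lceil\max(k,C^2)\rceil$ we have $\Gamma^*_{N_L}(S)\le L$, and so
we get a tuple $(h_i^L)$ as above. We claim that every relation among the
$h_i^L$ also holds among the $h_i^{L+1}$.

The pairs $(h_i^L,h_i^{L+1})$ generate a group $E$ with at most
$q(L)q(L+1)$ elements. Each $(g,g')\in E$ is therefore a positive word of
length at most $q(L)q(L+1)$ in these pairs. Pass from $g$ to $g'$ by
changing one letter at a time, starting from the right. The unchanged
prefix is $L$-Lipschitz, so
$$
\rho(g,g')\le q(L)q(L+1)\cdot L\cdot 2\epsilon_L\le\epsilon_0 .
$$
By Newman's theorem the group $\{g':(\id,g')\in E\}$ is trivial. This is
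the claim.

Since $h_i^L\to f_i$ uniformly, together with the inverses, all relations
among the $h_i^{L_0}$ hold among the $f_i$. Thus $S$ generates a quotient
of a finite group. Finally, $w$ is monotone, so $\Gamma_n(f)=O(w(n))$
implies $\Gamma^*_n(\{f\})=O(w(n))$. \qed

\section{The logarithmic lower bound}

This section contains the proof of Theorem~\ref{log}. We write
$\Gamma_n,\Gamma_n^*$ for the sequences of $f$, and $B(x,r)$ for open
balls. The letters $C,c$ stand for positive constants which depend only on
$M$ and, in case (a), on the open set. They may change from line to line.

\head{Idea of the proof:} Average a map of degree one along long orbit
segments. The average still has degree one and is nearly invariant, and its
Lipschitz constant is controlled by $\Gamma^*_n$. A volume count shows that
a typical fibre consists of a few small clusters, which $f$ permutes. Their
degrees add up to one. Hence, for any prime $\ell$, some cycle of clusters
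has length prime to $\ell$. This produces a definite volume of almost
periodic points. We pass to an iterate for which these points are almost
fixed, and repeat. Since the total volume is finite, the process stops, and
then an iterate with exponent prime to $\ell$ is close to the identity.
Varying $\ell$, we find that $f$ itself is close to the identity.

Averaging over orbits and counting the degree modulo a prime is the
classical way to prove Newman's theorem; compare \cite{D}. Lipschitz bounds
were used to control the size of an orbit space in \cite{RS}. Here there is
no compact group, and only finitely many iterates are under control.

\head{Passing to a cover.} Since $\Gamma^*_{mn}(f)\ge\Gamma_n^*(f^m)$, we
may replace $f$ by a power. We shall define
\begin{itemize}
\item an oriented connected Riemannian cover $X$ of $M$, and an
orientation-preserving lift $F\ne\id$ of $f$;
\item an open set $V\subset X$ fixed pointwise by $F$, and an $F$-invariant
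open set $X_0$ with $X\setminus X_0\subset V$;
\item a complete simply connected $d$-manifold $H$ of non-positive
curvature;
\item a group $\Pi$ of isometries of $X$ and of $H$, commuting with $F$,
with $X/\Pi$ compact.
\end{itemize}

In case (a), let $X$ be $M$ if $M$ is orientable, and its orientation cover
otherwise. Choose a lift $F$ which is the identity on a ball $V$. Let
$X_0$ be the complement of a smaller closed ball $B_0\subset V$. Put
$H=\RR^d$ and $\Pi=\{1\}$.

In cases (b) and (c), use a metric of non-positive curvature. Put
$X=X_0=H=\widetilde M$, $V=\emptyset$ and $\Pi=\pi_1(M)$. In case (c) we
may assume that $f$ fixes the base point. Let $f_*$ be the induced element
of $\operatorname{Out}(\Pi)$ in case (b), and of $\operatorname{Aut}(\Pi)$
in case (c). For $0\le j\le n$, the element $f_*^j$ is represented by an
automorphism sending the generators to words of length at most
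$C\Gamma_n^*$. So if $f_*$ has infinite order, then $n\le e^{C\Gamma_n^*}$
and the theorem follows. Otherwise we may assume that $f_*$ is trivial.
Then $f$ has a lift $F$ commuting with $\Pi$, and in case (c) we can take
$F$ with a fixed point. This lift is at bounded distance from the identity,
so it preserves orientation.

\begin{lemma}[Test maps]\label{test}
There are $C_0\ge1$ and $0<r_0\le1$ such that for every $a\in X\setminus V$
there is a $\Pi$-equivariant $C_0$-Lipschitz map $\psi:X\to H$ with the
following properties. For $y_0=\psi(a)$ and all $0<r\le r_0$,
\begin{itemize}
\item[(i)] $\overline{X_0}\cap\psi^{-1}B(y_0,3r)\subset B(a,C_0r)\subset X_0$;
\item[(ii)] $\deg(\psi,X_0,y)=\pm1$ for $y\in B(y_0,3r)$;
\item[(iii)] $\dist(\psi F^tx,\psi x)\le C_0\Gamma_{|t|}$ for all $x\in X$
and $t\in\ZZ$;
\item[(iv)] $B(y_0,3r)$ is disjoint from its non-trivial $\Pi$-translates.
\end{itemize}
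\end{lemma}

\head{Proof:} Consider case (a). Let $\chi$ be a smooth compactly supported
function on $[0;\infty)$ which equals $1$ near $0$, takes the value $1/2$
only at $1$, and has $\chi'(1)\ne0$. The map
$$
z\mapsto\big(1-2\chi(|z|),\ \chi(|z|)z_2,\ \ldots,\ \chi(|z|)z_d\big)
$$
of $\RR^d$ is constant outside a compact set. Its only zeros are $\pm e_1$,
and they are non-degenerate. Given $a_*\in X\setminus V$, choose a chart
$\RR^d\to X$ sending $e_1$ to $a_*$ and $-e_1$ to an interior point of
$B_0$. Transplant the map to $X$ and extend it by a constant. By the
inverse function theorem, the resulting $\psi$ satisfies (i) and (ii) for
all $a$ near $a_*$ and all small $r$. Property (iii) holds because $\psi$
is bounded, and (iv) is empty. Since $X\setminus V$ is compact, finitely
many such maps suffice.

In cases (b) and (c) take $\psi=\id$. Only (iii) needs proof. The function
$\dist(F^tx,x)$ is $\Pi$-invariant and $2\Gamma_{|t|}$-Lipschitz, so it is
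enough to bound it at one point $x_0$. In case (c) take a fixed point of
$F$.

In case (b), fix a finite generating set $\Sigma$ of $\Pi$ and consider the
convex function $\Delta(z)=\max_{\gamma\in\Sigma}\dist(\gamma z,z)$. We
claim that it is proper. Suppose that $\Delta(z_i)$ is bounded and
$z_i\to\infty$. Write $z_i=g_ix_i$, with $g_i\in\Pi$ and $x_i$ in a compact
set. The elements $g_i^{-1}\gamma g_i$, $\gamma\in\Sigma$, move $x_i$ a
bounded distance. So along a subsequence they do not depend on $i$. Then
the elements $g_ig_j^{-1}$ are central, hence trivial, which contradicts
$z_i\to\infty$. Being proper and convex, $\Delta$ satisfies
$\dist(z,x_0)\le C(1+\Delta(z))$. Finally, $F$ commutes with $\Pi$, so
$\Delta(F^tx_0)\le\Gamma_{|t|}\Delta(x_0)$. \qed

\medskip
Put $\|g\|=\sup_{x\in X}\dist(gx,x)$. Note that $\|g^{-1}\|=\|g\|$ and
$\|gh\|\le\|g\|+\|h\|$. Let $C_1$ be a large constant, to be specified in
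the proofs below. We call a triple $(L,r,K)$ {\it admissible} if
$$
L\ge1,\qquad 0<r\le r_0,\qquad K\in\ZZ,\qquad K\ge C_1(L/r)^d .
$$

\begin{prop}\label{power}
Let $(L,r,K)$ be admissible, let $\ell$ be a prime, and let $Q$ be the
largest divisor of $K!$ prime to $\ell$. Let $T\ge1$ be an integer, and
suppose that $\Gamma^*_N\le L$ for $N=TK^{2K^2}$. Then
$$
\|F^{jQ^K}\|\le3C_0Lr\qquad\text{for }0\le j<T .
$$
\end{prop}

\head{Proof of Theorem~\ref{log}:} Fix $\eta$ with
$0<\eta<\min(r_0,\|F\|)$. Given $L\ge1$, define two admissible triples
$(L,r_1,K_1)$ and $(L,r_2,K_2)$ by
$$
r_1=\frac{\eta}{6C_0L},\qquad r_2=\frac{r_1}{K_1},\qquad
K_i=\big\lceil C_1(L/r_i)^d\big\rceil .
$$
Put $T=K_2^{2K_2^2}$ and $N=T^2$. We claim that $\Gamma_N^*>L$. Suppose
not.

Apply Proposition~\ref{power} to the first triple and a prime larger than
$K_1$. With $q_0=(K_1!)^{K_1}$ we get
$$
\|F^{jq_0}\|\le\eta/2\qquad(0\le j<T).
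$$
Next apply it to the second triple and to each prime $\ell\le K_1$. We get
integers $q_\ell\le K_2^{K_2^2}$, with $q_\ell$ prime to $\ell$, such that
$$
\|F^{jq_\ell}\|\le\eta/(2K_1)\qquad(0\le j<T).
$$
No prime divides both $q_0$ and all the $q_\ell$. Hence there are integers
$0\le j_\ell<q_0$ and $j_0\ge0$ with
$$
\sum_\ell j_\ell q_\ell=1+j_0q_0 .
$$
Here $j_\ell<q_0\le T$ and $j_0<\sum_\ell q_\ell\le T$. Therefore
$$
\|F\|\le\|F^{j_0q_0}\|+\sum_\ell\|F^{j_\ell q_\ell}\|\le\eta ,
$$
contrary to the choice of $\eta$. This proves the claim.

Now $K_1\le C(L^2/\eta)^d$ and $K_2\le C(L^2/\eta)^{d(d+1)}$, so
$$
\log N=4K_2^2\log K_2\le C(L^2/\eta)^{2d(d+1)+1/2}=C_\eta L^{(2d+1)^2}.
$$
Take $L=\Gamma_n^*$. The claim gives $n<N$, and so
$\log n\le C_\eta(\Gamma_n^*)^{(2d+1)^2}$. \qed

\head{Averages.} It remains to prove Proposition~\ref{power}. Any points
$y_1,\ldots,y_T$ of $H$ have a barycentre $b(y_1,\ldots,y_T)$, the unique
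minimum point of $\sum\dist(\cdot,y_j)^2$. It is symmetric in the $y_j$ and
commutes with isometries. By \cite[Theorem~6.3]{S} it satisfies
\begin{equation}\label{bar}
\dist\big(b(y_1,\ldots,y_T),b(y_1',\ldots,y_T')\big)\le
\frac1T\sum_{j=1}^T\dist(y_j,y_j').
\end{equation}
Fix $a\in X\setminus V$, and let $\psi$ and $y_0$ be as in
Lemma~\ref{test}. Given positive integers $q,T$ with $\Gamma^*_{qT}\le L$,
put $h=F^q$ and
$$
p(x)=b\big(\psi x,\psi hx,\ldots,\psi h^{T-1}x\big).
$$
By \eqref{bar}, the map $p$ is $C_0L$-Lipschitz, and
\begin{equation}\label{near}
\dist(px,\psi x)\le C_0\max_{0\le j<T}\dist(h^jx,x).
\end{equation}
The tuples defining $p(x)$ and $p(hx)$ differ in one entry. So
Lemma~\ref{test}(iii) gives
\begin{equation}\label{inv}
\dist(phx,px)\le\tau:=C_0L/T .
\end{equation}
Moreover, $p$ is $\Pi$-equivariant, lies within $C_0L$ of $\psi$, and
equals $\psi$ on $\partial X_0$. The geodesic homotopy from $\psi$ to $p$
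is thus proper and constant on $\partial X_0$. Hence, for $0<r\le r_0$, the
set $p(\partial X_0)$ misses $B(y_0,3r)$, and
\begin{equation}\label{deg}
\deg(p,X_0,y)=\pm1\qquad\text{for }y\in B(y_0,3r).
\end{equation}
For a $\Pi$-invariant measurable set $E\subset X$ write $|E|=\vol(E/\Pi)$.
The set $\Omega=X_0\cap p^{-1}B(y_0,2r)$ is disjoint from its non-trivial
$\Pi$-translates, so
\begin{equation}\label{volume}
\vol(\Omega\cap E)\le|E|,\qquad\text{and in particular}\quad
\vol\Omega\le|X|<\infty .
\end{equation}

The following lemma is the heart of the argument.

\begin{lemma}[Closing lemma]\label{closing}
Let $(L,r,K)$ be admissible and let $\ell$ be a prime. Let $p$ be the
average above, with $T\ge K^3J$ for an integer $J\ge1$. Then there is a set
$G\subset B(y_0,r)$ with $\vol G\ge\frac12\vol B(y_0,r)$ which has the
following property. For every $y\in G$ there are $x\in X_0\cap p^{-1}(y)$
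and an integer $1\le k\le K$, not divisible by $\ell$, such that
$$
\dist(h^{kj}x,x)\le r/C_0\qquad\text{whenever }0\le kj\le J .
$$
\end{lemma}

\head{Proof of Proposition~\ref{power}:} For $i=0,\ldots,K$ put
$$
T_i=T(QK^3)^{K-i},\qquad\Lambda_i=\{jQ^i:0\le j<T_i\},
$$
$$
P_i=\{x\in X:\dist(F^tx,x)\le r/C_0\ \text{ for all }t\in\Lambda_i\}.
$$
We have $\Lambda_{i+1}\subset\Lambda_i$, so the closed $\Pi$-invariant sets
$P_i$ increase with $i$. Also $Q^iT_i\le T_0\le N$, because
$QK^3\le K^{2K}$.

Fix $a\in X\setminus V$. We claim that $P_K$ meets $B(a,C_0r)$. Suppose
that it does not. For $i<K$, apply Lemma~\ref{closing} to the average $p$
with parameters $Q^i$ and $T_i$, taking $J=QT_{i+1}$. Let $y\in G$, and let
$x$ and $k$ be given by the lemma. Since $k$ divides $Q$, we have
$x\in P_{i+1}$. On the other hand, $x\notin P_i$. For otherwise
\eqref{near} would give $\psi x\in B(y_0,2r)$, and Lemma~\ref{test}(i)
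would put $x$ in $B(a,C_0r)\cap P_K$. Thus
$$
G\subset p\big(\Omega\cap(P_{i+1}\setminus P_i)\big).
$$
The map $p$ multiplies volumes by at most $(C_0L)^d$. So \eqref{volume}
yields
$$
|P_{i+1}\setminus P_i|\ge c\,(r/L)^d .
$$
Summing over $i<K$, we get $|X|\ge cK(r/L)^d\ge cC_1$. This is false if
$C_1$ is large enough, and the claim follows.

Take $x\in P_K\cap B(a,C_0r)$. For $t\in\Lambda_K$ the map $F^t$ is
$L$-Lipschitz, so
$$
\dist(F^ta,a)\le LC_0r+r/C_0+C_0r\le3C_0Lr .
$$
This holds for every $a\in X\setminus V$, and the points of $V$ are fixed.
\qed

\head{Proof of Lemma~\ref{closing}:} Put $A=C_0L$ and
$\epsilon=r/(2C_0K)$. For $y\in B(y_0,r)$ and $0<s\le2\epsilon$ consider
$$
W_s=W_s(y)=X_0\cap p^{-1}B(y,s),\qquad Z=X_0\cap p^{-1}(y).
$$
The open set $W_s$ lies in $\Omega$ and has compact closure in $X_0$. The
set $Z$ is non-empty by \eqref{deg}. Since balls are connected and
$p(\partial X_0)$ misses $B(y_0,3r)$, we have $B(x,s'/A)\subset W_{s+s'}$
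whenever $x\in W_s$ and $s+s'\le2\epsilon$. Likewise $B(z,s/A)\subset W_s$
for $z\in Z$.

\smallskip
1) {\it Typical fibres are small.} By Fubini's theorem and \eqref{volume},
$$
\int_{B(y_0,r)}\vol W_{2\epsilon}(y)\,dy\le C\epsilon^d .
$$
Hence $\vol W_{2\epsilon}(y)\le C(\epsilon/r)^d$ on a set $G$ which fills
at least half of $B(y_0,r)$. Fix $y\in G$. A ball of radius
$\epsilon/(2A)$ has volume at least $c(\epsilon/L)^d$. So, if $C_1$ is
large, $W_{2\epsilon}$ contains at most $K$ disjoint balls of this radius.

This has two consequences. First, a maximal $(\epsilon/A)$-separated subset
of $W_\epsilon$ has at most $K$ points. Thus $K$ balls of radius $\epsilon$
cover $W_\epsilon$, and
\begin{equation}\label{diam}
\text{every component of $W_\epsilon$ has diameter at most }
2K\epsilon=r/C_0 .
\end{equation}
Second, for $\epsilon/2\le s\le\epsilon$ at most $K$ components of $W_s$
meet $Z$, since each of them contains a ball of radius $\epsilon/(2A)$.

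\smallskip
2) {\it A stable partition.} The components of $W_s$ divide $Z$ into
classes. As $s$ runs from $\epsilon/2$ to $\epsilon$, this partition
becomes coarser, and it changes at most $K-1$ times. It is therefore
constant on some interval
$$
I=[s_0;\,s_0+\epsilon/(2K)]\subset[\epsilon/2;\epsilon].
$$
Denote its classes by $Z_\alpha$. For $s\in I$, let $U_\alpha(s)$ be the
component of $W_s$ containing $Z_\alpha$. By excision, the integer
$e_\alpha=\deg(p,U_\alpha(s),y)$ does not depend on $s\in I$, and
\eqref{deg} gives
\begin{equation}\label{sum}
\sum_\alpha e_\alpha=\pm1 .
\end{equation}
If $C_1\ge8C_0^2$, then $K\ge8C_0^2L/r$, and so
$$
(J+1)\tau\le\frac{2C_0L}{K^3}\le\frac{r}{4C_0K^2}=\frac{\epsilon}{2K}.
$$
Put $s_1=s_0+\tau$. Then $s_1+i\tau\in I$ for $-1\le i\le J$.

\smallskip
3) {\it The map $h$ permutes the classes of non-zero degree.} By
\eqref{inv},
$$
W_{s_1-\tau}\subset hW_{s_1}\subset W_{s_1+\tau}.
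$$
Let $e_\alpha\ne0$ and $U=U_\alpha(s_1)$. On $\partial U$ we have
$\dist(px,y)=s_1>\tau$. So the geodesic homotopy from $p$ to $p\circ h$
avoids $y$ on $\partial U$. Since $h$ preserves orientation,
$$
\deg(p,hU,y)=\deg(p\circ h,U,y)=e_\alpha\ne0 .
$$
In particular $hU$ meets $Z$. The set $hU$ is connected and lies in
$W_{s_1+\tau}$, so it meets exactly one class $Z_\beta$. It is also a
component of $hW_{s_1}\supset W_{s_1-\tau}$, so it contains
$U_\beta(s_1-\tau)$. Hence $hU\cap Z=Z_\beta$ and $e_\beta=e_\alpha$.

Different $\alpha$ give disjoint sets $hU$. Therefore
$\sigma:\alpha\mapsto\beta$ is a permutation of $\{\alpha:e_\alpha\ne0\}$
which preserves $e_\alpha$.

\smallskip
4) {\it Conclusion.} A cycle of $\sigma$ contributes a multiple of its
length to the sum \eqref{sum}. So some cycle has length $k\le K$ not
divisible by $\ell$. Let $\alpha$ belong to this cycle, and take
$x\in Z_\alpha$.

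For $e_\beta\ne0$ and $0\le i<J$, the set $hU_\beta(s_1+i\tau)$ is
connected, lies in $W_{s_1+(i+1)\tau}$, and contains $Z_{\sigma\beta}$. It
is therefore contained in $U_{\sigma\beta}(s_1+(i+1)\tau)$. By induction,
$$
h^ix\in U_{\sigma^i\alpha}(s_1+i\tau)\qquad(0\le i\le J).
$$
If $k$ divides $i$, then $h^ix$ and $x$ lie in the same component of
$W_\epsilon$. The lemma now follows from \eqref{diam}, and the proof of
Theorem~\ref{log} is complete. \qed

\section{Diffeomorphisms with prescribed growth}

Finally, we prove Theorem~\ref{nogap}. Denote the circle action by $R_t$.
It has a free orbit. A tubular neighbourhood of this orbit is $S^1\times D$,
where $S^1=\RR/\ZZ$ acts by translations and $D$ is an open ball in
$\RR^{d-1}$. Let $\xi$ be a smooth compactly supported vector field on $D$
with $\xi(y)=y$ near the origin, and let $\phi^s$ be its flow. The function
$$
g(s)=\max_{|t|\le s}\|D\phi^t\|_\infty
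$$
is continuous, and $g(s)\ge e^s$.

For $\alpha\in\RR$ and a function $v\in C^\infty(S^1)$ of zero mean, put
$$
f(\theta,y)=\big(\theta+\alpha,\ \phi^{v(\theta)}y\big)
$$
on $S^1\times D$, and $f=R_\alpha$ elsewhere. This is a
$C^\infty$-diffeomorphism isotopic to the identity. With
$S_n(\theta)=\sum_{0\le j<n}v(\theta+j\alpha)$ we have
$$
f^n(\theta,y)=\big(\theta+n\alpha,\ \phi^{S_n(\theta)}y\big),\qquad
f^{-n}(\theta+n\alpha,y)=\big(\theta,\ \phi^{-S_n(\theta)}y\big).
$$
Since $S_n$ has zero mean, the values of $\pm S_n$ fill the interval
$|t|\le\|S_n\|_\infty$. Differentiating the two formulas, we see that
$\Gamma_n(f)$ is comparable, uniformly in $n$, to
$$
\Phi_n(\alpha,v)=g(\|S_n\|_\infty)+\|S_n'\|_\infty .
$$
It is thus enough to find $\alpha$ and $v$ with
$\limsup\Phi_n(\alpha,v)/u(n)=1$.

\head{Construction:} We build rational numbers $\alpha_k$, with reduced
denominators $q_k$, and trigonometric polynomials $v_k$ of zero mean and
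degree less than $q_k$. We also choose integers
$n_1\le m_1<n_2\le m_2<\cdots$. Start with $\alpha_1=0$ and $v_1=0$.

Suppose that $\alpha_k$ and $v_k$ are given. Summing geometric series, we
see that $\Phi_n(\alpha,v_k)$ is bounded uniformly in $n$ and in $\alpha$
from a neighbourhood $I$ of $\alpha_k$. Choose $n_k$, larger than $m_{k-1}$
if $k>1$, so that
$$
\Phi_n(\alpha,v_k)\le u(n)/2\qquad(n\ge n_k,\ \alpha\in I).
$$
Put $v^b=v_k+b\sin(2\pi q_k\theta)$. Choose $b_0>0$ so small, and shrink
$I$ so much, that for all $\alpha\in I$, $0\le b\le b_0$ and $n<n_k$
\begin{equation}\label{small}
|\alpha-\alpha_k|+\|v^b-v_k\|_{C^k}
+|\Phi_n(\alpha,v^b)-\Phi_n(\alpha_k,v_k)|\le2^{-k}.
\end{equation}

For the rotation by $\alpha_k$, the new term contributes
$nb\sin(2\pi q_k\theta)$ to $S_n$. Hence $\Phi_n(\alpha_k,v^{b_0})$ grows
exponentially, and it exceeds $u(n)$ for some $n\ge n_k$. Choose a rational
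$\alpha_{k+1}\in I$ with denominator $q_{k+1}>q_k$, so close to $\alpha_k$
that $\Phi_n(\alpha_{k+1},v^{b_0})>u(n)$ for this $n$.

The numbers $\Phi_n(\alpha_{k+1},v^b)$ are bounded uniformly in $n$ and
$b\in[0;b_0]$, while $u(n)\to\infty$. So the function
$$
b\mapsto\max_{n\ge n_k}\frac{\Phi_n(\alpha_{k+1},v^b)}{u(n)}
$$
is continuous on $[0;b_0]$. It is at most $1/2$ at $b=0$ and exceeds $1$ at
$b=b_0$. Choose $b$ at which it equals $1$, put $v_{k+1}=v^b$, and let
$m_k\ge n_k$ be an index where the maximum is attained.

\head{Proof of Theorem~\ref{nogap}:} By \eqref{small}, the sequence
$\alpha_k$ converges to some $\alpha$, and $v_k$ converges in $C^\infty$ to
some $v$ of zero mean. For $n_k\le n<n_{k+1}$ the same estimate gives
$$
|\Phi_n(\alpha,v)-\Phi_n(\alpha_{k+1},v_{k+1})|\le1 .
$$
Therefore $\Phi_n(\alpha,v)\le u(n)+1$ for all $n\ge n_1$, and
$\Phi_{m_k}(\alpha,v)\ge u(m_k)-1$ for all $k$. Thus
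$\limsup\Phi_n(\alpha,v)/u(n)=1$, as required. \qed

\end{document}
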